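# The sharp $L^p$ constants for the dyadic square function when $1<p<3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang (1991) found the best constants in the $L^p$ inequalities between a dyadic, or conditionally symmetric, martingale and its square function, with two exceptions: the lower inequality for $1<p<2$ and the upper inequality for $2<p<3$. We settle both cases, also for Hilbert-space-valued martingales. The answer is one elementary expression in $2^{1/p}$, and it differs from Davis's constant for Brownian motion.

## 1. Introduction

Let $(f_n)_{n\ge0}$ be a martingale in a separable Hilbert space, with $v_0=f_0$ and $v_n=f_n-f_{n-1}$. Put $S_n^2=\sum_{j\le n}|v_j|^2$, $S(f)=\lim S_n$ and $\|f\|_p=\sup_n\|f_n\|_p$. The martingale is *conditionally symmetric* if, for $n\ge1$, the conditional law of $v_n$ given the past is symmetric. Dyadic martingales are the main example, and for them $S(f)$ is the Haar square function.

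### Known results

Burkholder [1] proved that every martingale satisfies
$$(p-1)\|S(f)\|_p\le\|f\|_p\quad(1<p\le2),\qquad \|f\|_p\le(p-1)\|S(f)\|_p\quad(p\ge2).$$
Davis [3] found the best constants for stopped Brownian motion. In both of these inequalities, $p-1$ is then replaced by $\mu_p$, the largest zero of the parabolic cylinder function $\mathcal D_p$. The reverse inequalities hold with a constant $\nu_p$, the smallest positive zero of a confluent hypergeometric function.

Wang [5] proved that Davis's constants are valid and sharp for conditionally symmetric martingales, and for the Haar system, in three cases:
$$\|f\|_p\le\nu_p\|S(f)\|_p\ \ (0<p\le2),\qquad \nu_p\|S(f)\|_p\le\|f\|_p\ \ (p\ge2),\qquad \|f\|_p\le\mu_p\|S(f)\|_p\ \ (p\ge3).$$
There is no lower inequality for $p\le1$, so two cases remain. To my knowledge, the best previous information in those cases is that the sharp constant lies between $p-1$ and $\mu_p$.

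### The new result

**Theorem.** Let
$$C_p=\bigl(2^{1-1/p}-1\bigr)\sqrt{\frac{2^{1/p}+1}{2^{1/p}-1}}.$$
Every conditionally symmetric martingale in a separable Hilbert space satisfies
$$C_p\|S(f)\|_p\le\|f\|_p\quad(1<p<2),\qquad\qquad \|f\|_p\le C_p\|S(f)\|_p\quad(2<p<3).$$
Both inequalities are sharp, already for real dyadic martingales. Moreover, $C_p<\mu_p$ for $1<p<2$ and $C_p>\mu_p$ for $2<p<3$. Thus Davis's constant fails throughout both ranges.

In particular, the dyadic square function has norm exactly $1/C_p$ on $L^p[0,1]$ for $1<p<2$. At $p=3/2$ this is $1.833\ldots$, compared with Burkholder's bound $2$. The formula gives $C_2=1=\mu_2$ and $C_3=\sqrt3=\mu_3$, so it joins Wang's results continuously.

### Method

The starting point is an idea of Christensen and Fischer [2] from the Chow–Robbins game. They write the Brownian value function, due to Shepp [4], as a positive mixture of the functions $e^{ax-a^2t/2}$. Since $\cosh a\le e^{a^2/2}$, the mixture is superharmonic for the random walk.

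In our two ranges, Davis's function is a *negative* mixture of this kind, so every jump has a defect of the wrong sign. We add a positive mixture with the opposite frequencies. We then show that the worst remaining defect has small enough curvature to be absorbed in the stopping region. This produces a special function to which Burkholder's method [1] applies.

## 2. The extremal martingale and notation

Fix $p\in(1,3)\setminus\{2\}$. Write $C=C_p$ and
$$\lambda=2^{1/p},\qquad z_*=\sqrt{\frac{\lambda+1}{\lambda-1}},\qquad x_*=\frac{z_*}{\lambda},\qquad d_*=\sqrt{1-\lambda^{-2}}.$$
Then $x_*+d_*=z_*$ and $x_*-d_*=(2-\lambda)x_*=C$. Since $\lambda>5/4$, we have $x_*>\frac43C$.

**Sharpness.** Let $f_0=1$. Take steps $v_j=\pm(\lambda-1)\lambda^{j-1}$ with fair signs, and stop after the first minus sign. This happens at step $j$ with probability $2^{-j}=\lambda^{-jp}$, and then
$$f_j=(2/\lambda-1)\lambda^j,\qquad S_j^2=z_*^{-2}\lambda^{2j}+\frac2{\lambda+1}.$$
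Hence $\mathbb E|f_n|^p=n(2/\lambda-1)^p+1$ and $\mathbb ES_n^p=nz_*^{-p}+O(1)$. So $\|f_n\|_p/\|S_n\|_p\to C$, and neither inequality can be improved.

**Notation.** For $0<d<1$ put
$$s=\sqrt{1-d^2},\qquad \Theta=d\,\partial_d,\qquad \omega=d^{-4}s^{4-p}.$$
Let $\epsilon=\max\{2,\,p(\lambda^2-1)\}$ and $\tau=3-\epsilon$. Define
$$Z(d)=1-s^p\quad(p>2),\qquad Z(d)=\tfrac12(d/d_*)^\epsilon\quad(p<2).$$

**Lemma 1.**

(a) We have $0<\tau\le1$. If $p>2$, then $\tau=1$ and $C<\sqrt3$. If $p<2$, then $C\le\tau$.

(b) We have $Z\le1-s^p$, with equality at $d_*$. Also $\Theta Z>0$ and $\Theta Z(d_*)<3Z(d_*)$. The function $\omega\,(\Theta-\epsilon)Z$ is nondecreasing.

*Proof.* (a) Put $\xi=1/p$. The quantity $p(\lambda^2-1)=(4^\xi-1)/\xi$ increases in $\xi$, and equals $2$ at $\xi=\frac12$ and $3$ at $\xi=1$. Also $C_p$ increases in $p$, and $C_3=\sqrt3$.

Let $p<2$. Quadratic interpolation at $0,\frac12,1$ gives $4^\xi\le1+\xi+2\xi^2$ on $[\frac12,1]$, so $\tau\ge2(1-\xi)$. Convexity gives $2^{1-\xi}-1\le2(\sqrt2-1)(1-\xi)$. Since $z_*\le\sqrt2+1$, we get $C\le\tau$.

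(b) At $d_*$, the function $1-s^p$ equals $\frac12$, and $\Theta\log(1-s^p)=p(\lambda^2-1)<3$.

For $p<2$, the power series of $1-s^p$ in $d$ has nonnegative coefficients. Its logarithm is therefore convex in $\log d$, which gives $Z\le1-s^p$. In this case $(\Theta-\epsilon)Z=0$.

For $p>2$, put $\eta=d^2/s^2$. Then
$$\omega(\Theta-2)Z=\frac{p\eta-2\bigl((1+\eta)^{p/2}-1\bigr)}{\eta^2}=-\frac{p(p-2)}2\int_0^1(1-\xi)(1+\xi\eta)^{p/2-2}\,\mathrm d\xi,$$
which increases in $\eta$. ∎

## 3. Inequalities for the subgaussian defect

For $y>0$ let $\theta=y\,\partial_y$ and
$$\psi=e^{y^2/2}-\cosh y,\qquad \chi=y^2\cosh y-y\sinh y,\qquad r=\chi/\psi.$$
Then $\theta\psi=y^2\psi+\chi$. Define
$$k_\pm=e^{\pm y}\psi,\qquad h_\pm=(\theta-\epsilon)k_\pm,\qquad \Xi_\pm=\pm(\theta-4-y^2)h_\pm.$$
Thus $\theta k_\pm=(y^2\pm y+r)k_\pm$.

**Lemma 2.** For all $y>0$ and $\epsilon=3-\tau\in[2,3]$:

1. $0<r\le4$, and $\theta\psi/\psi$ is increasing. Moreover $\theta k_-\ge\frac{17}5k_-$, $\ \theta k_+\ge3yk_+$ and $h_+\ge\frac94yk_+$.
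2. $\Xi_+\ge0$.
3. $\Xi_-\ge\frac{1+9\tau}{20}\,y\,\theta k_-$.
4. $\bigl[\frac85y(r-y)+\frac43(y^2-y+r)+2(r-y-1)\bigr]k_-\le\frac12y^3$.
5. $(4r-y-3)k_-\le\frac25y^3$.

*Proof.* Write
$$M=\frac{12\psi}{y^4}=\sum_{i\ge0}b_iy^{2i},\qquad Y=\frac{12\chi}{y^4}=\sum_{i\ge0}b_ir_iy^{2i},$$
where
$$b_i=12\,\frac{(2i+3)!!-1}{(2i+4)!},\qquad r_i=\frac{(2i+4)(2i+2)}{(2i+3)!!-1}.$$
The $b_i$ begin $1,\frac7{30},\frac{13}{420},\frac{59}{18900}$. The $r_i$ decrease, and begin $4,\frac{12}7,\frac6{13},\frac5{59}$.

*Part 1.* The bounds on $r$ follow from $0<r_i\le4$. The ratio $\theta\psi/\psi$ increases because $\psi$ has nonnegative coefficients.

From $\theta\psi=y^2\psi+\chi$ we get $(2i+6)b_{i+1}\ge b_i$. Together with $2b_1=\frac7{15}$, this gives $(2i+2)b_{i+1}\ge\frac7{15}b_i$ for all $i$. Hence
$$\theta k_\pm/k_\pm\ge4\pm y+\tfrac7{15}y^2.$$
The three remaining bounds follow by minimizing quadratics.

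*Part 2.* Since $r\le4$, we have $M'\le yM$ and $M\le e^{y^2/2}$. For $\epsilon=2$,
$$\Xi_+=(\theta-4)(\theta-2-y^2)k_+=\tfrac1{12}y^5e^y\bigl[(y-1)M+(y-2)M'+Y+Y'\bigr].$$
The bracket is positive for $y\ge2$. For $y<2$ it is at least $4-(1+y-y^2)M\ge4-e^{y-y^2/2}>0$.

In general, $\Xi_+\ge0$ says that $y^{-4}e^{-y^2/2}h_+$ is nondecreasing. Passing from $2$ to $\epsilon$ multiplies $h_+$ by $1-(\epsilon-2)/(\theta k_+/k_+-2)$, which is positive and nondecreasing.

*Part 3.* Eliminating $y^2\psi=\theta\psi-\chi$ gives
$$e^y\,\Xi_-=\bigl[(1+y)\theta-(3+\epsilon)y-4\epsilon\bigr]\psi+(y+\epsilon+3-\theta)\chi.$$
The claim is affine in $\epsilon$, so it suffices to treat $\epsilon=2$ and $\epsilon=3$.

For $\epsilon=2$,
$$12y^{-4}e^y\bigl(\Xi_--\tfrac12y\theta k_-\bigr)=\sum_i b_iy^{2i}\bigl[\tfrac12y^2+(i-3)y+2i-4+r_i(y+1-2i)\bigr].$$
The terms with $i\ge3$ are nonnegative. The first three sum to $y$ times
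$$1-\tfrac{11}{30}y-\tfrac1{15}y^2+\tfrac1{840}y^3(62-14y+13y^2)\ \ge\ 1-\tfrac{13}{30}y+\tfrac1{15}y^2\ >\ 0.$$
Here we used $62-14y+13y^2\ge56$ and $y^3\ge2y^2-y$.

For $\epsilon=3$, the bound $e^y\theta k_-\le\theta\psi$ gives
$$12y^{-4}e^y\bigl(\Xi_--\tfrac1{20}y\theta k_-\bigr)\ge\sum_i b_iy^{2i}\bigl[(1.9\,i-2.2)y+2i-8+r_i(y+2-2i)\bigr].$$
The terms with $i\ge5$ are nonnegative. The terms $i=3,4$ are nonnegative for $y\ge1$, and their sum is at least $-0.01y$ for $y\le1$. The first three sum to $y$ times
$$(1.8-1.4y+0.33y^2)+\tfrac1{1050}y^3(67y-160).$$
The first summand exceeds $0.31$. The second has its minimum at $y=120/67$ and exceeds $-0.22$. So the whole series is positive.

*Part 4.* The claim is $yA\le6e^y$, where
$$A=\sum_i b_iy^{2i}\bigl[r_i(\tfrac85y+\tfrac{10}3)-\tfrac4{15}y^2-\tfrac{10}3y-2\bigr].$$
The terms with $i\ge2$ are negative. The first two give $A\le\frac{34}3+\frac{46}{15}y+\frac35y^2-\frac18y^3$. Using $y^3\ge2y^2-y$ and $y^4\ge3y^2-\frac94$, we obtain
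$$6e^y-yA\ \ge\ 6-\tfrac{16}3y-\tfrac1{15}y^2+\tfrac25y^3+\tfrac38y^4\ \ge\ \tfrac15(5-3y)^2.$$

*Part 5.* In the same way,
$$\sum_i b_iy^{2i}(4r_i-y-3)\le13-y+\tfrac9{10}y^2-\tfrac7{30}y^3\le13,$$
and $\frac{13}{12}ye^{-y}\le\frac{13}{12e}<\frac25$. ∎

## 4. Exponential mixtures

The defect of a function $F(x,t)$ under a jump of size $d$ ending at time $1$ is
$$\Delta F(x,d)=\tfrac12\bigl[F(x+d,1)+F(x-d,1)\bigr]-F(x,s^2).$$
Call $F$ *homogeneous* if $F(x,t)=t^{p/2}F(x/\sqrt t,1)$. Since $\lambda^{-p}=\frac12$, every homogeneous $F$ satisfies
$$\Delta F(x_*,d_*)=\tfrac12F(C,1).\tag{1}$$

For $t>0$ let
$$G(x,t)=\int_0^\infty\Bigl[e^{ax-a^2t/2}-1-ax-\mathbf 1_{\{p>2\}}\tfrac{a^2}2(x^2-t)\Bigr]a^{-p-1}\,\mathrm da.$$
The integral converges, $G$ is homogeneous, and $G_t+\frac12G_{xx}=0$. For $B,D\ge0$ put
$$W(x,t)=B\,G(x,t)-G(-x,t)-Dt^{p/2},\qquad w(z)=W(z,1).$$
For $z>0$ define
$$\mathcal L\phi=z\phi''-(p-1)\phi'=z^p(z^{1-p}\phi')',\qquad m(z)=\int_0^\infty a^{2-p}e^{-az-a^2/2}\,\mathrm da.$$
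Homogeneity and the heat equation give the first identity below. Differentiating it gives the second:
$$pw-zw'=-w''-pD,\qquad \mathcal Lw=w'''\ge m>0.\tag{2}$$

In the rest of this section and in Sections 5–6, the independent variables are $d\in(0,1)$ and the lower landing point $\ell=x-d\ge0$. In particular, $\Theta$ is taken at fixed $\ell$. Put $c=\ell d$ and
$$\langle F\rangle_\pm=\int_0^\infty F(ad)\,e^{\pm a\ell-a^2/2}a^{-p-1}\,\mathrm da.$$
Inside $\langle\cdot\rangle_\pm$, the symbols $k,h,\Xi$ mean $k_\pm,h_\pm,\Xi_\pm$. Note that $\Theta\langle F\rangle_\pm=\langle\theta F\rangle_\pm$ and $\langle y^3\rangle_-=d^3m(\ell)$.

The polynomials subtracted in $G$ have zero defect, and
$$\Delta\bigl(e^{ax-a^2t/2}\bigr)=-e^{ax-a^2/2}\psi(ad).$$
With $N=\langle k\rangle_-$ and $P=\langle k\rangle_+$, it follows that
$$\Delta W(\ell+d,d)=N-BP-D(1-s^p)\ \le\ H(\ell,d):=N-BP-DZ,\tag{3}$$
with equality when $d=d_*$. The function $H$ is strictly decreasing in $\ell$.

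For $F=h$, $yk$ or $k$, integration by parts in $a$ gives $d^2\langle\theta F\rangle_\pm=\langle(pd^2+y^2\mp cy)F\rangle_\pm$. There are no boundary terms, because $F=O(y^4)$ at zero and $d<1$. Equivalently,
$$s^2\langle\theta F\rangle_\pm=\langle(\theta-y^2-pd^2\pm cy)F\rangle_\pm.$$
Set
$$Q_\pm=\langle\Xi+cyh\rangle_\pm,\qquad X_\pm=\langle y\,\theta k\rangle_\pm.$$
By Lemma 2 these are positive for $\ell>0$. Since $s^2\Theta\omega=-(4-pd^2)\omega$, the three choices of $F$ give, respectively,
$$s^2\,\Theta\bigl(\omega\langle h\rangle_\pm\bigr)=\pm\omega Q_\pm,\tag{4}$$
$$s^2X_\pm+(p-1)d^2\langle yk\rangle_\pm\mp c\langle y^2k\rangle_\pm=\langle y(r\pm y)k\rangle_\pm,\tag{5}$$
$$s^2\langle\theta k-k\rangle_-\le\langle(r-y-1)k\rangle_-.\tag{6}$$

## 5. The curvature of the worst defect

**Proposition 3.** Let $B>0$ and $D\ge0$. Put
$$\Phi(\ell)=\sup_{0<d<1}H(\ell,d),\qquad I=\{\ell\in(0,\tfrac43C):\Phi(\ell)>0\}.$$
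Then $I$ is an open interval, possibly empty. For $\ell\in I$ there is exactly one $d$ with $H>0$ and $\Theta H=0$, and it attains the supremum. The function $\Phi$ is smooth on $I$, and
$$\mathcal L\Phi\le\tfrac12m\quad\text{on }I.$$

*Proof.* The set $I$ is an open interval because $H$ is continuous and decreasing in $\ell$. Fix $\ell\in I$.

*Step 1: the maximizer.* As $d\to0$, we have $H\to0$. As $d\to1$, $N$ stays bounded and $P\to\infty$. So the supremum is attained at a critical point.

Let $d_0$ be any critical point with $\rho=H(\ell,d_0)>0$. Consider
$$\gamma=\omega(\Theta-\epsilon)(H-\rho)=\omega\langle h\rangle_--B\omega\langle h\rangle_+-D\omega(\Theta-\epsilon)Z+\epsilon\rho\,\omega.$$
Since $\omega$ decreases, (4) and Lemma 1(b) give
$$s^2\Theta\gamma\le-\omega(Q_-+BQ_+)<0.$$
Also $\gamma(d_0)=0$, and $\gamma$ has the sign of $\Theta\bigl(d^{-\epsilon}(H-\rho)\bigr)$. Hence $H<\rho$ for all $d\ne d_0$, which proves uniqueness.

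At $d_0$ we have $\Theta\gamma=\omega\Theta^2H$, so
$$-s^2\Theta^2H\ge Q_-+BQ_+>0.\tag{7}$$
By the implicit function theorem, $\Phi$ is smooth. Evaluating everything at the maximizer from now on,
$$\Phi'=H_\ell,\qquad \Phi''=H_{\ell\ell}+\frac{(\Theta H_\ell)^2}{-\Theta^2H}.$$

*Step 2: separating the two mixtures.* Differentiation under the integral gives
$$-dH_\ell=\langle yk\rangle_-+B\langle yk\rangle_+,\qquad -d\,\Theta H_\ell=X_-+BX_+,$$
$$d^2H_{\ell\ell}=\langle y^2k\rangle_--B\langle y^2k\rangle_+.$$
By (7) and Cauchy–Schwarz, $d^3\mathcal L\Phi\le E_-+BE_+$, where
$$E_\pm=cs^2\frac{X_\pm^2}{Q_\pm}+(p-1)d^2\langle yk\rangle_\pm\mp c\langle y^2k\rangle_\pm.$$

*Step 3: the term $E_-$.* Lemma 2(1) gives $h_-\ge\frac{2+5\tau}{17}\theta k_-$. With Lemma 2(3), this yields
$$\frac{Q_-}{cX_-}\ge\frac{1+9\tau}{20c}+\frac{2+5\tau}{17}.$$
Now use $c<\frac43C$ and Lemma 1(a). For $p>2$, the right side is at least $\frac{\sqrt3}8+\frac7{17}>\frac58$. For $p<2$, it is at least
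$$\tfrac{27}{80}+\tfrac2{17}+\tfrac3{80\tau}+\tfrac{5\tau}{17}>0.45+0.21>\tfrac58.$$
So $cX_-/Q_-\le\frac85$. The other two terms of $E_-$ are positive, so (5) gives
$$E_-\le\tfrac85\langle y(r-y)k\rangle_-.$$

*Step 4: the term $E_+$.* By Lemma 2(2), $Q_+\ge c\langle yh\rangle_+$. Cauchy–Schwarz and Lemma 2(1) give
$$\frac{cX_+^2}{Q_+}\le\Bigl\langle\frac{y(\theta k)^2}{h}\Bigr\rangle_+=X_++\Bigl\langle\frac{\epsilon yk}{h}\,\theta k\Bigr\rangle_+\le X_++\tfrac43\Theta P.$$
For $0\le r\le4$ we have $y(r+y)\le\frac43(y^2+y+r)$, as one checks at $r=0$ and $r=4$. Hence (5) gives $E_+\le\frac43(1+s^2)\Theta P$.

The equation $\Theta H=0$ implies $B\Theta P\le\Theta N$. Also $\frac43\theta k_-\le2(\theta k_--k_-)$ by Lemma 2(1). Using (6), we obtain
$$BE_+\le\tfrac43(1+s^2)\langle\theta k\rangle_-\le\bigl\langle\bigl[\tfrac43(y^2-y+r)+2(r-y-1)\bigr]k\bigr\rangle_-.$$

Adding Steps 3 and 4 and applying Lemma 2(4) gives $d^3\mathcal L\Phi\le\frac12\langle y^3\rangle_-=\frac12d^3m(\ell)$. ∎

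## 6. Choosing the parameters

Given $z_0>0$, define a nonnegative $C^1$ function $R$ by
$$R=0\ \text{ on }[z_0,\infty),\qquad R'(z)=-z^{p-1}\int_z^{z_0}w'''(\xi)\,\xi^{-p}\,\mathrm d\xi\ \text{ on }(0,z_0].$$
On $(0,z_0)$ we have $\mathcal LR=w'''=\mathcal Lw$. So there are constants $\alpha,\alpha_0$ with
$$w-R=\alpha z^p+\alpha_0\quad\text{on }(0,z_0].\tag{8}$$
In particular, $R$ extends continuously to $0$.

**Proposition 4.** There exist $B>0$, $D\ge0$ and $z_0\in(C,\frac43C)$ such that
$$2H(\ell,d)\le R(\ell)\qquad(\ell\ge0,\ 0<d<1),\tag{9}$$
with equality at $(C,d_*)$.

*Proof.* A superscript $*$ denotes evaluation at $(C,d_*)$. Let $B_1=(\Theta N/\Theta P)^*$. For $B\in[0,B_1]$, define $D=D(B)\ge0$ by $(\Theta H)^*=0$.

*Step 1: matching the slope.* At $(C,d_*)$ we have $s^2>\frac14$, so (6) gives $\langle\theta k\rangle_-\le\langle(4r-4y-3)k\rangle_-$. Also $B\Theta P\le\Theta N$. By Lemma 2(1) and 2(5), at this point
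$$-dH_\ell\le\langle yk+\tfrac13\theta k\rangle_-\le\tfrac13\langle(4r-y-3)k\rangle_-\le\tfrac2{15}d^3m(C).$$
Since $d_*^2<\frac34$, we get $0<-2H_\ell^*<\frac15m(C)$.

The function $z^{3-p}m(z)=\int_0^\infty a^{2-p}e^{-a-a^2/(2z^2)}\,\mathrm da$ is increasing. So the choice $z_0=\frac43C$ would give
$$-R'(C)\ge m(C)\,C^2\int_C^{4C/3}\xi^{-3}\,\mathrm d\xi=\tfrac7{32}m(C)>\tfrac15m(C).$$
The quantity $-R'(C)$ vanishes for $z_0=C$ and increases strictly with $z_0$. Hence there is a unique $z_0=z_0(B)\in(C,\frac43C)$ with $R'(C)=2H_\ell^*$, and it is continuous in $B$.

*Step 2: if $B>0$ and $0<2H^*\le R(C)$, then (9) holds.* By Proposition 3, we have $C\in I$, $\Phi(C)=H^*$ and $\Phi'(C)=H_\ell^*$. On the interval $I\cap(0,z_0)$,
$$\mathcal L(R-2\Phi)\ge w'''-m\ge0.$$
Thus $z^{1-p}(R-2\Phi)'$ is nondecreasing there, and it vanishes at $C$. So $R-2\Phi$ has its minimum at $C$, and this minimum is nonnegative.

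On $(0,z_0)\setminus I$ we have $H\le0\le R$. By continuity, (9) holds for all $\ell\in[0,z_0]$. For $\ell>z_0$ it follows because $H$ decreases in $\ell$.

*Step 3: matching the value.* At $B=0$, Lemmas 1(b) and 2(1) give
$$DZ^*\ge\tfrac13D(\Theta Z)^*=\tfrac13(\Theta N)^*>N^*.$$
Thus $2H^*<0<R(C)$.

At $B=B_1$ we have $D=0$. In terms of $x=\ell+d>0$, the quantities $N$ and $P$ are the total masses of the measures
$$e^{\mp ax}\,\psi(ad)\,e^{-a^2/2}a^{-p-1}\,\mathrm da.$$
Their density ratio $e^{2ax}$ increases in $a$. By Chebyshev's association inequality, the increasing function $(\theta\psi/\psi)(ad)$ has at least as large a mean for the $P$-measure as for the $N$-measure. This has two consequences:

- $\Theta P/P>\Theta N/N$, because $\theta k_\pm/k_\pm=\theta\psi/\psi\pm y$.
- $P/N$ is nondecreasing in $d$ when $x$ is fixed.

The first gives $H^*=N^*-B_1P^*>0$. Since $0<x_*-z_0<d_*$, the second then gives $H(z_0,x_*-z_0)>0=R(z_0)$. So (9) fails at $B_1$, and Step 2 forces $2H^*>R(C)$.

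By continuity, some $B\in(0,B_1)$ has $2H^*=R(C)>0$. Step 2 completes the proof. ∎

## 7. Proof of the inequalities

Take the parameters of Proposition 4. For $x\ge0$ and $t>0$ set
$$u=w-R,\qquad U(x,t)=t^{p/2}u(x/\sqrt t).$$

**Proposition 5.**

(a) $(p-2)\alpha>0$, and $U(x,t)\ge\alpha\,(x^p-C^pt^{p/2})$.

(b) $\Delta U(x,d)\le0$ whenever $0\le d\le x$ and $d<1$.

(c) $U_x+2xU_t\le0$.

*Proof.* Suppose first that $x\ge d>0$ and $x\ge sz_0$. Then $U(x,s^2)=W(x,s^2)$, so (3) and (9) give
$$\Delta U(x,d)=\Delta W(x,d)-\tfrac12R(x-d)-\tfrac12R(x+d)\le0.\tag{10}$$
Equality holds at $(x_*,d_*)$, which is an interior point of this region. By (1), $u(C)=0$, so $\alpha_0=-\alpha C^p$ in (8).

(a) Let $q=u-\alpha(z^p-C^p)$. This $C^1$ function vanishes on $[0,z_0]$, and $\mathcal Lq=w'''>0$ beyond $z_0$. Hence $q$ and $q'$ are positive on $(z_0,\infty)$, which proves the majorization.

For $x\ge d>0$ we have
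$$\partial_x\Delta U=\alpha pJ+\tfrac12\bigl[q'(x+d)+q'(x-d)\bigr]-s^{p-1}q'(x/s),\tag{11}$$
where $J=\frac12\bigl[(x+d)^{p-1}+(x-d)^{p-1}\bigr]-x^{p-1}$ has the sign of $p-2$. The left side of (11) vanishes at the interior maximum $(x_*,d_*)$. There $s^{p-1}=\lambda/2$, so
$$\alpha pJ=\tfrac12(\lambda-1)\,q'(z_*)>0.$$
Therefore $(p-2)\alpha>0$.

(b) The case $d=0$ is trivial, and (10) covers $x\ge sz_0$. If $0<d\le x<sz_0$, the last term in (11) vanishes and the other terms are nonnegative. Thus $\Delta U(x,d)\le\Delta U(sz_0,d)\le0$.

(c) By homogeneity, we must show that the continuous function $\varphi=u'/z+pu-zu'$ is nonpositive on $(0,\infty)$.

For $z\ge z_0$, (2) gives $z\varphi\le w'-zw''$. The right side has derivative $-zw'''<0$. At $z_0$ it equals
$$-w'''(z_0)-(p-2)w'(z_0)=-w'''(z_0)-(p-2)\alpha p\,z_0^{p-1}<0.$$
So $\varphi<0$ on $[z_0,\infty)$. On $(0,z_0]$, the function $\varphi=\alpha p(z^{p-2}-C^p)$ is increasing by (a), so it is negative there too. ∎

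**Arbitrary jumps.** Let $\mathbf x,\mathbf v$ be vectors in the Hilbert space and let $t>0$. We claim that
$$\tfrac12\sum_\pm U\bigl(|\mathbf x\pm\mathbf v|,\ t+|\mathbf v|^2\bigr)\le U(|\mathbf x|,t).\tag{12}$$
By scaling, assume $t+|\mathbf v|^2=1$. Write the two numbers $|\mathbf x\pm\mathbf v|$ as $x+d$ and $x-d$, with $0\le d\le x$.

The triangle inequality gives $x\ge|\mathbf x|$, and the parallelogram law gives $x^2+d^2=|\mathbf x|^2+|\mathbf v|^2$. In particular $d<1$. By (b), the left side of (12) is at most
$$U(x,1-d^2)=U\bigl(x,\ t+x^2-|\mathbf x|^2\bigr).$$
By (c), the function $\xi\mapsto U(\xi,\,t+\xi^2-|\mathbf x|^2)$ is nonincreasing for $\xi\ge|\mathbf x|$. This proves (12).

Taking $\mathbf x=0$ and letting $t\to0$ gives $u(1)\le0$. So (12) also holds for $\mathbf x=0$ and $t=0$, if we set $U(0,0)=0$.

**Conclusion.** We may assume that the right side of the inequality to be proved is finite. Then every $v_n$ is in $L^p$. Since $|f_n|\le\sqrt{n+1}\,S_n$ and $u$ is continuous, $U(|f_n|,S_n^2)$ is integrable. By conditional symmetry and (12), it is a supermartingale. Therefore
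$$\alpha\bigl(\mathbb E|f_n|^p-C^p\,\mathbb ES_n^p\bigr)\le\mathbb E\,U(|f_n|,S_n^2)\le u(1)\,\mathbb E|f_0|^p\le0.$$
We have $\alpha<0$ for $p<2$ and $\alpha>0$ for $p>2$. Letting $n\to\infty$ proves both inequalities.

## 8. Comparison with Davis's constant

Let $g(z)=-G(-z,1)$, which is $w$ with $B=D=0$. By (2), it solves $g''-zg'+pg=0$. By homogeneity, $g(z)\sim-\Gamma(-p)z^p$ as $z\to\infty$. So $g$ is a nonzero multiple of $e^{z^2/4}\mathcal D_p(z)$. Since $\mathcal Lg>0$, it is a strictly convex function of $z^p$ on $(0,\infty)$.

For $1<p<2$, the defining integral gives $g(0)>0$, and $g$ is negative for large $z$. For $2<p<3$, both signs are reversed. In either case, $\mu_p$ is the only positive zero of $g$.

Finally, (1) and (3) give $g(C_p)=2N(C_p,d_*)>0$. Hence $C_p<\mu_p$ for $1<p<2$, and $C_p>\mu_p$ for $2<p<3$. This completes the proof of the Theorem. ∎
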